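\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{note}{Note}
\numberwithin{equation}{section}

\newcommand{\B}{\mathfrak{B}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\KL}{KL}

\title{On the exponent in the corners theorem for Abelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

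\begin{abstract}
Let $G$ be a finite Abelian group, and suppose that $A\subseteq G\times G$ contains no triple $\{(x,y),(x+d,y),(x,y+d)\}$ with $d\ne0$. We prove that
$|A|\le |G|^2\exp(-(\log|G|)^{1/11-o(1)})$. In groups of bounded exponent $1/11$ can be replaced by $1/8$. The previous exponents were $1/600$ for general groups and $1/178$ for $\mathbf F_2^n$.
\end{abstract}

\maketitle

\section{Introduction.}

Let $a_3(N)$ be the largest density of a subset of $\{1,\dots,N\}$ without three--term arithmetic progressions. Roth \cite{Roth} proved that $a_3(N)\to0$, and Behrend \cite{Be} showed that $a_3(N)\gg\exp(-C(\log N)^{1/2})$. An upper bound of the same shape,
\[
 a_3(N)\ll\exp(-c(\log N)^{1/12}),
\]
was found by Kelley and Meka \cite{KM}. The exponent was raised to $1/9$ by Bloom and Sisask \cite{BS} and to $1/6-o(1)$ by Raghavan \cite{Ra}.

We study the two--dimensional version of this problem. Let $G$ be a finite Abelian group. A \emph{corner} is a triple
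\[
 \{(x,y),\ (x+d,y),\ (x,y+d)\}\subseteq G\times G,\qquad d\ne0 .
\]
Denote by $\alpha(G)$ the largest density of a subset of $G\times G$ without corners. Ajtai and Szemer\'edi \cite{AS} proved that $\alpha(\Z/N\Z)\to0$, and Gowers \cite{Go} asked for a reasonable rate of decay. Shkredov obtained one, first for the integers \cite{Sh1} and then for all groups \cite{Sh2}.

\begin{theorem}[Shkredov]
We have $\alpha(G)\ll(\log\log|G|)^{-1/22}$.
\end{theorem}

The best bound known to us is that of Jaber, Liu, Lovett, Ostuni and Sawhney \cite{JLLOS}.

\begin{theorem}[Jaber, Liu, Lovett, Ostuni, Sawhney]
We have $\alpha(G)\le\exp(-c(\log|G|)^{1/600})$, where $c>0$ is an absolute constant. For $G=\mathbf F_2^n$ the exponent $1/600$ can be replaced by $1/178$.
\end{theorem}

Our main result is the following.

\begin{theorem}\label{main}
For every $\eps>0$ there is $C=C(\eps)$ such that every finite Abelian group $G$ satisfies
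\[
 \alpha(G)\le C\exp\bigl(-(\log|G|)^{1/11-\eps}\bigr).
\]
If $G$ has exponent $m\ge2$, then also
\[
 \alpha(G)\le C\exp\bigl(-(\log|G|/\log m)^{1/8-\eps}\bigr).
\]
\end{theorem}

\begin{note}
By Behrend's example, $1/11$ cannot be replaced by a number greater than $1/2$. We do not reach $1/2$. To do so would also determine the exponent in Roth's theorem.
\end{note}

The proof occupies \S\S2--6. Apart from standard properties of entropy it is self--contained. Let $A$ have density $e^{-L}$. As in \cite{Sh1,Sh2,JLLOS}, we look for a Bohr set and two uniform subsets of it on whose product $A$ is regular. There these sets are reached by an iteration, and uniformity has to be restored after each step. We obtain them at once, as the maximum point of a single functional.

In \S2 we introduce smooth measures which replace the Bohr sets of \cite{Bo}; smoothed Bohr sets were used earlier in \cite{Gr}. We also prove an almost--periodicity theorem in total variation. It rests on the sampling method of Croot and Sisask \cite{CS} and Sanders \cite{Sa}. The formulation in total variation and the passage to square roots appear in the work of Hosseini, Kelley and Lovett \cite{HKL}, and distributions of almost--periods in that of Fei \cite{Fei}. For two summands these papers have a cubic bound for the rank. We need an almost quadratic one.

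In \S3 we consider the grid norms of Kelley, Lovett and Meka \cite{KLM}. The idea of counting corners with these norms, and of sifting relative to a sparse majorant, comes from \cite{JLLOS}; for efficient sifting in dense graphs see \cite{KL}. Theorem \ref{relsift} is a relative sifting theorem with a short proof and much smaller losses than the one in \cite{JLLOS}.

In \S4 we show that a non--uniform function has increased density on a Bohr set, and that the rank of this set is proportional to the logarithm of the increase. The proportionality allows us to pay for all increments together.

In \S5 we define the functional and study its maximum point. This gives two functions of density $\exp(-L^{3+o(1)})$ on a Bohr set of rank $L^{8+o(1)}$ and radius $\exp(-L^{3+o(1)})$. In \S6 we find a corner, provided that this Bohr set is not too small.

\section{On Bohr sets.}

Fix $0<\eta<1/100$, and let $L$ be large in terms of $\eta$. A quantity is \emph{fixed} if it does not depend on $L$. Implied constants may depend on fixed quantities, and $o(1)$ refers to $L\to\infty$, uniformly in all other data. Let $k$ be the least even integer not less than $L^{1+\eta}$, and put
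\begin{gather*}
 k_1=\lceil L^{1+2\eta}\rceil,\qquad n=\lceil L^{2+3\eta}\rceil,\qquad p=L^{2+4\eta},\qquad M=L^{3+5\eta},\\
 b_0=L^{5+9\eta},\qquad \kappa=L^{5+10\eta},\qquad Q=L^{100}.
\end{gather*}
A measure is a non--negative function on a finite set, and $|\mu|$ is its total mass. We write
\[
 \ip f\mu=\sum_xf(x)\mu(x),\quad (f*\mu)(z)=\sum_xf(z-x)\mu(x),\quad (f\star\mu)(z)=\sum_xf(z+x)\mu(x).
\]
Thus $\ip{f\star\mu}{\nu}=\ip f{\mu*\nu}=\ip{f\star\nu}\mu$. The notation $f\approx g$ means that $f=(1+O(L^{-50}))g$ pointwise. Shannon entropy and relative entropy are denoted by $\Ent$ and $\KL$.

\begin{definition}
A \emph{frame} is a pair $\B=(\Gamma,\ell)$, where $\Gamma$ is a non--empty set of at most $L^{10}$ characters of $G$, and the \emph{level} $\ell\ge0$ is an integer. Put
\[
 \|x\|_\B=Q^\ell\max_{\gamma\in\Gamma}|1-\gamma(x)|,
\]
and let $\beta_\B$ be the probability measure proportional to $\exp(-\|x\|_\B)$. We write $(\Gamma',\ell')\ge(\Gamma,\ell)$ if $\Gamma'\supseteq\Gamma$ and $\ell'\ge\ell$. Put $\B^{+i}=(\Gamma,\ell+i)$. The frames $\B^{+i}$ with $i=O(\log^2L)$ are called \emph{close} to $\B$.
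\end{definition}

\begin{lemma}\label{bohr}
Let $\B=(\Gamma,\ell)$, $\B'\ge\B^{+1}$, $\beta=\beta_{\B'}$ and $0\le u\le L^{30}$.
\begin{enumerate}
\item We have $\sum_t\beta(t)e^{u\|t\|_\B}\approx1$ and $\beta\{t:\|t\|_\B>1\}\le e^{-Q/3}$.
\item If $\omega>0$ and $\omega(x+t)\le e^{u\|t\|_\B}\omega(x)$ for all $x,t$, then $\omega*\beta\approx\omega$.
\item If $G$ has exponent $m$, then $\max\beta_\B\le e\cdot\min(7Q^\ell,m)^{|\Gamma|}/|G|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\B'$ have $h$ characters. For each of them cut the arc of its possible values into seven equal parts. By the pigeonhole principle,
$|\{\|t\|_{\B'}\le2v\}|\le7^h|\{\|t\|_{\B'}\le v\}|$ for all $v>0$. Integration over $v$ gives $\sum_t\beta(t)\exp(\|t\|_{\B'}/2)\le7^h$. Since $\|t\|_\B\le\|t\|_{\B'}/Q$, part (1) follows from the inequalities of Jensen and Markov. Part (2) follows from (1). Finally, the set $\{\|t\|_\B\le1\}$ has density at least $(7Q^\ell)^{-|\Gamma|}$, again by the pigeonhole principle, and it contains the common kernel of $\Gamma$. This gives (3).
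\end{proof}

\begin{definition}
A \emph{window} of $\B$ is a probability measure $\omega$ on $G$ such that $\omega(x+t)\le e^{\|t\|_\B}\omega(x)$ for all $x,t$. Let $\W(\B)$ be the set of windows. Let $\D(\B,b)$ be the set of probability measures $\mu$ such that $\mu\le e^b\omega$ for some $\omega\in\W(\B)$. A probability measure $\xi$ is \emph{$(\B,c)$--narrow} if, for some centre $x_0$, it is supported on $\{\|x-x_0\|_\B\le1\}$ and satisfies $\xi\le e^c\beta_{\B^{+1}}(\cdot-x_0)$.
\end{definition}

The classes $\W(\B)$ and $\D(\B,b)$ increase with $\B$. They are closed under reflection and under convolution with any probability measure. A normalized product of at most $Q$ windows of $\B$ is a window of $\B^{+1}$.

\begin{lemma}\label{local}
Let $a,b\le L^{10}$, $\mu\in\D(\B,b)$, $0\le f\le e^a$ and $\ip f\mu\ge1$. Then there is a $(\B,a+b+\log L)$--narrow measure $\xi$ with $\ip f\xi\ge(1-o(1))\ip f\mu$.
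\end{lemma}

\begin{proof}
Write $\mu=F\omega$ with $F\le e^b$, and put $\beta=\beta_{\B^{+1}}$. Then $\mu\approx\sum_u\omega(u)F\beta(\cdot-u)$. Restrict each piece $F\beta(\cdot-u)$ to $\{\|x-u\|_\B\le1\}$, and discard the pieces of mass less than $e^{-a}/L$. This decreases the integral of $f$ by $o(1)$. One of the remaining pieces, after normalization, is the required $\xi$.
\end{proof}

The next lemma is a local form of Chang's lemma \cite{Ch}. For the method compare \cite{Lee}.

\begin{lemma}\label{chang}
Let $\B=(\Gamma,\ell)$, $|\Gamma|\le L^9$, and let $\pi$ be a probability measure with $\KL(\pi\|\beta_\B)\le D\le L^{19/2}$. Then there is a frame $\B'=(\Gamma',\ell+1)\ge\B$ with $|\Gamma'\setminus\Gamma|\le32D$ such that $\ip{|1-\gamma|}{\beta_{\B'}}=o(1)$ for every character $\gamma$ with $|\ip\gamma\pi|\ge1/2$.
\end{lemma}

\begin{proof}
Call such characters large. Start with $\omega_0=\beta_\B$. If some large $\gamma_i$ satisfies $|\ip{\gamma_i}{\omega_{i-1}}|\le1/8$, choose $|c_i|=1$ with $\ip{c_i\gamma_i}\pi\ge1/2$, and let $\omega_i$ be the probability measure proportional to $\omega_{i-1}\exp(\frac14\operatorname{Re}c_i\gamma_i)$. The normalizing factor is at most $1+\frac1{32}+\frac1{16}$. Hence
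\[
 0\le\KL(\pi\|\omega_i)\le D-i/8+3i/32,
\]
and the process stops at some $i\le32D$. Let $\Gamma'=\Gamma\cup\{\gamma_1,\dots,\gamma_i\}$. Every large $\gamma$ now satisfies $|\ip\gamma{\omega_i}|>1/8$, and so
\[
 |1-\gamma(t)|\le8\|\omega_i(\cdot+t)-\omega_i\|_1\le8\bigl(\exp((i+1)\|t\|_{(\Gamma',\ell)})-1\bigr).
\]
It remains to apply Lemma \ref{bohr}(1).
\end{proof}

\begin{theorem}\label{periods}
Let $\B$ have at most $L^9$ characters. Let $\mu\in\D(\B,a)$ and $\mu'\in\D(\B,b)$, where $a,b\ge1$ and $ab\le L^9$. Then there is a frame $\B'\ge\B$, with $O(ab\log^4L)$ new characters and two new levels, such that
\[
 \|\mu*\mu'*\beta_{\B'}-\mu*\mu'\|_1=o(1).
\]
\end{theorem}

\begin{proof}
Let $\mu\le e^a\omega$, and let $\sigma$ be a probability measure on $\{\|t\|_\B\le1\}$. Then
\begin{equation}\label{growth}
 \Ent(\mu*\sigma)\le\ip{-\log\omega}{\mu*\sigma}\le\ip{-\log\omega}\mu+1\le\Ent(\mu)+2a .
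\end{equation}
The same holds for $\mu'$ with $b$ in place of $a$. Let $\pi_0$ be $\beta_{\B^{+1}}$ conditioned on $\{\|t\|_\B\le L^{-30}\}$, a set of measure at least $1/2$. Put $J=\lceil20\log_2L\rceil$ and $m_0=\lceil bJ^3\rceil$.

For $0\le i\le J$ we construct probability measures $\mu_i$ and $\pi_i$. Each $\mu_i$ is a convolution of $\mu$ with fewer than $2^{i+1}$ measures supported on $\{\|t\|_\B\le2L^{-30}\}$, so \eqref{growth} applies to all convolutions below. With $s_i=\Ent(\mu_i*\pi_i)-\Ent(\mu_i)$ we require
\begin{equation}\label{invariant}
 \KL(\pi_i\|\pi_0)+2^im_0s_i\le2am_0(i+1),\qquad\|\mu_i*\mu'-\mu*\mu'\|_1\le i\sqrt{8b/m_0}.
\end{equation}
For $i=0$ take $\mu_0=\mu$.

Suppose that $\mu_i,\pi_i$ are constructed, and put $m=2^im_0$. Take independent $s\sim\pi_i$ and $y_1,\dots,y_m\sim\mu_i$. Let $U=(y_1+s,\dots,y_m+s)$, and let $\pi_U$ be the law of $s$ given $U$. The coordinates of $U$ are independent given $s$. Hence the mutual information satisfies $I(s;U)\le ms_i$, and
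\begin{equation}\label{post}
 \E_U\KL(\pi_U\|\pi_0)\le\KL(\pi_i\|\pi_0)+ms_i .
\end{equation}
Given $U$, draw $s'$ from $\pi_U$ independently of $s$, and let $\nu$ be the law of $t=s-s'$. Since $(s',U)$ has the same law as $(s,U)$, the variable $y_1+t$ has law $\mu_i$.

Let $x$ be independent of all these variables, with any law $\xi$. The $y_j$ are independent and play symmetric roles, so
\[
 mI(x+t;y_1)\le I(x+t;y_1,\dots,y_m)\le\Ent(\xi*\nu)-\Ent(\xi).
\]
The sum $(x+t)+y_1$ has law $\xi*\mu_i$. If its two terms were independent, it would have law $\xi*\nu*\mu_i$. Pinsker's inequality therefore gives
\[
 \|\xi*\mu_i-\xi*\nu*\mu_i\|_1^2\le\frac2m\bigl(\Ent(\xi*\nu)-\Ent(\xi)\bigr).
\]
Apply this to $\xi=\mu'*\nu^{*j}$, $0\le j<l$, and use \eqref{growth} and the Cauchy--Schwarz inequality. For all $l\le2^{i+1}$ we get
$\|\mu_i*\nu^{*l}*\mu'-\mu_i*\mu'\|_1\le\sqrt{8b/m_0}$.

By \eqref{growth} there is $l<2^{i+1}$ such that $\mu_{i+1}=\mu_i*\nu^{*l}$ satisfies
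$\Ent(\mu_{i+1}*\nu)-\Ent(\mu_{i+1})\le2a/2^{i+1}$. The measure $\nu$ is the average of the convolutions of $\pi_U$ with its reflection. By concavity, $\E_U\Ent(\mu_{i+1}*\pi_U)\le\Ent(\mu_{i+1}*\nu)$. Together with \eqref{post}, this shows that \eqref{invariant} holds for $i+1$ with $\pi_{i+1}=\pi_U$ for some $U$.

At the end we have $s_J=o(1)$, $\|\mu_J*\mu'-\mu*\mu'\|_1=o(1)$ and $\KL(\pi_J\|\beta_{\B^{+1}})=O(abJ^4)$. Put $f=\sqrt{\mu_J}$ and $f_0=\sqrt{\mu_J*\pi_J}$. Relative entropy dominates the squared Hellinger distance, so
\[
 \sum_t\pi_J(t)\|f(\cdot-t)-f_0\|_2^2\le\sum_t\pi_J(t)\KL\bigl(\mu_J(\cdot-t)\,\|\,\mu_J*\pi_J\bigr)=s_J .
\]
Thus $\|f*\pi_J\|_2\ge1-o(1)$, while $\|f\|_2=1$. By Parseval's identity, all but $o(1)$ of the squared Fourier mass of $f$ lies on the characters with $|\ip\gamma{\pi_J}|\ge1/2$. Let $\B'$ be given by Lemma \ref{chang}, applied to $\B^{+1}$ and $\pi_J$. Then $\sum_t\beta_{\B'}(t)\|f(\cdot-t)-f\|_2^2=o(1)$. Since $\|\mu_J(\cdot-t)-\mu_J\|_1\le2\|f(\cdot-t)-f\|_2$, we obtain $\|\mu_J*\beta_{\B'}-\mu_J\|_1=o(1)$, and the theorem follows.
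\end{proof}

\section{On uniformity.}

In this section $X,Y,V$ are finite probability spaces, and norms and inner products are taken with respect to their measures. The measure of $X$ is $\mu_X$. For a real kernel $H$ on $X\times V$ put
\[
 H_x=H(x,\cdot),\quad Hv(x)=\ip{H_x}v,\quad H^*\mu(z)=\sum_x\mu(x)H(x,z),\quad H_{\vec z}(x)=\prod_{i=1}^lH(x,z_i),
\]
where $\vec z=(z_1,\dots,z_l)$.

\begin{definition}
The \emph{grid norm} of $H$ of order $l$ is given by
\[
 \|H\|_{[l]}^{2l}=\E_{x,x'}\ip{H_x}{H_{x'}}^l=\E_{\vec z}\,(\E_xH_{\vec z}(x))^2 .
\]
\end{definition}

For $H\ge0$ it increases with $l$ and with $H$. If $H'$ is a kernel on $Y\times V$, then the Cauchy--Schwarz inequality in $\vec z$ gives
\begin{equation}\label{cs}
 \bigl(\E_{x,y}\ip{H_x}{H'_y}^k\bigr)^{1/k}\le\|H\|_{[k]}\|H'\|_{[k]} .
\end{equation}
The following counting lemma is essentially from \cite{KM,KLM}.

\begin{lemma}\label{count}
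Let $H,H'\ge0$. Suppose that $\|H\|_{[k_1]}\le1+o(1)$ and $\|(1-H\one)_+\|_{k_1}=o(1)$, and that the same holds for $H'$. Then $\ip{H_x}{H'_y}=1+o(1)$ outside a set of pairs $(x,y)$ of measure at most $e^{-k}$.
\end{lemma}

\begin{proof}
Put $\K(x,x')=\ip{H_x}{H_{x'}}$ and $\K_0(x,x')=\ip{H_x-1}{H_{x'}-1}$. Since $k_1/k\to\infty$, for every fixed $\delta>0$ we have
\[
 \E\,\K^{k+1}\one_{\K\ge1+\delta}\le(1+\delta)^{k+1-k_1}\E\,\K^{k_1}\le\delta^{k+1}.
\]
Hence $\|(\K-1)_+\|_{k+1}=o(1)$. As $\K_0=(\K-1)+(1-H\one(x))+(1-H\one(x'))$, also $\|(\K_0)_+\|_{k+1}=o(1)$. The odd moment $\E\K_0^{k+1}$ is an average of squares, so $\|\K_0\|_{k+1}\le2\|(\K_0)_+\|_{k+1}$. Therefore $\|H-1\|_{[k]}=o(1)$, and the same holds for $H'$. Now write
$\ip{H_x}{H'_y}-1=\ip{H_x-1}{H'_y}+\ip1{H'_y-1}$,
and apply \eqref{cs} and Markov's inequality.
\end{proof}

\begin{lemma}\label{posterior}
Let $H>0$ and $\max H\le e^N\min H$. Let $\mu_0$ be a probability measure on $X$. Suppose that $\|H^*\mu\|_t\le\Lambda$ for all probability measures $\mu\le e^{Nl}\mu_0$. Then
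\[
 \E_{z_1,\dots,z_l}\Bigl(\sum_x\mu_0(x)H_{\vec z}(x)\Bigr)^t\le\Lambda^{tl}.
\]
\end{lemma}

\begin{proof}
Fix $z_1,\dots,z_{l-1}$, and apply the hypothesis to the probability measure proportional to $\mu_0H(\cdot,z_1)\cdots H(\cdot,z_{l-1})$. Then use induction on $l$.
\end{proof}

With $t=2$ this gives $\|H\|_{[l]}\le\Lambda$. The next theorem gives a sharp bound for the grid norm even when $\Lambda$ is large. The measures of very small density enter only through $\Lambda^{l/n}$.

\begin{theorem}\label{relsift}
Let $H>0$ and $\max H\le e^N\min H$. Suppose that $\|Hv\|_n\le\lambda\|v\|_{3/2}$ for all $v$, and that $\|H^*\mu\|_4\le\Lambda$ for all probability measures $\mu\le e^{N(n+l)}\mu_X$. Then
\[
 \|H\|_{[l]}^{1+l/n}\le\lambda\Lambda^{l/n}.
\]
\end{theorem}

\begin{proof}
Let $\vec z\in V^l$ and $\vec w\in V^n$. Put $m(\vec z)=\E_xH_{\vec z}(x)$, define $m(\vec w)$ in the same way, and put
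\[
 R(\vec z,\vec w)=\E_xH_{\vec z}(x)H_{\vec w}(x)/m(\vec w),\qquad \varrho(\vec z)^4=\E_{\vec w}\,m(\vec w)R(\vec z,\vec w)^4 .
\]
Lemma \ref{posterior} with $\mu_0=H_{\vec w}\mu_X/m(\vec w)$ gives $\E_{\vec z}R^4\le\Lambda^{4l}$. Also $\E_{\vec w}m(\vec w)=\|H\one\|_n^n\le\lambda^n$. Hence $\E\varrho^2\le\Lambda^{2l}\lambda^{n/2}$.

Let $u\ge0$ and $\|u\|_2=1$, so that $\|u^{4/3}\|_{3/2}=1$. By H\"older's inequality,
\[
 \E_xH_{\vec z}\,(Hu)^n=\E_{\vec w}\,m(\vec w)R(\vec z,\vec w)\prod_iu(w_i)
 \le\varrho(\vec z)\,\|H(u^{4/3})\|_n^{3n/4}\le\varrho(\vec z)\lambda^{3n/4}.
\]
Consequently $\E_xH_{\vec z}\,Hu\le\lambda^{3/4}m(\vec z)^{1-1/n}\varrho(\vec z)^{1/n}$. The maximum of the left--hand side over $u$ equals $\|H^*(H_{\vec z}\mu_X)\|_2$. Square and average over $\vec z$. We get
\[
 \|H\|_{[l+1]}^{2l+2}\le\lambda^{3/2}(\E\,m(\vec z)^2)^{1-1/n}(\E\varrho^2)^{1/n}\le\lambda^2\Lambda^{2l/n}\|H\|_{[l]}^{2l-2l/n}.
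\]
Since $\|H\|_{[l]}\le\|H\|_{[l+1]}$, the proof is complete.
\end{proof}

\section{Non--uniform case.}

In this section $\B$ has at most $L^9$ characters. We begin with an asymmetric variant of the sifting lemma of \cite{KM}.

\begin{lemma}\label{sift}
Let $K\ge2$ be fixed, $j\ge1/K$, $a\le L^9$ and $1\le b,c\le L^9$. Let $0\le f\le e^a$ and $f\star\beta_{\B^{+1}}\le e^c$. Suppose that $\xi$ is $(\B,c)$--narrow, $\mu\in\D(\B,b)$ and $\ip{f\star\xi}\mu\ge e^j$. Then there are
\[
 \nu\in\D\bigl(\B,O(a(a+b)/j)\bigr),\qquad\xi'\in\D\bigl(\B^{+2},O(c(a+b)/j)\bigr)
\]
such that $(\nu*\xi')\{f\star\xi\ge e^{j/4}\}\ge1-1/(1000K)$. In particular, $\ip{f\star\xi}{\nu*\xi'}\ge e^{j/5}$.
\end{lemma}

\begin{proof}
Note that $j\le a$. Let $\mu\le e^b\omega$, let $x_0$ be the centre of $\xi$, and put $\beta=\beta_{\B^{+1}}(\cdot-x_0)$ and $g=f\star\xi$. Since $g\le e^a$, we have $\omega\{g\ge e^{j/2}\}\ge e^{-a-b}/(2K)$. Let $m=\lceil C(a+b)/j\rceil$, where $C=C(K)$ is large. Give the tuple $(z,x_1,\dots,x_m)$ the weight
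\[
 \omega(z+x_1-x_0)\prod_{i=1}^m\xi(x_i)f(z+x_i).
\]
On the support of $\xi$ the first factor is within a factor $e$ of $\omega(z)$. So the total weight is at least $e^{mj/2-a-b-1}/(2K)$, and the tuples with $g(z)<e^{j/4}$ have weight at most $e^{mj/4+1}$.

Substitute $x=x_1$, $y=z+x_1$ and $\sigma_i=x_i-x_1$. The weight becomes $f_\sigma(y)\xi_\sigma(x)$, where
\[
 f_\sigma(y)=\omega(y-x_0)\prod_if(y+\sigma_i),\qquad\xi_\sigma(x)=\prod_i\xi(x+\sigma_i).
\]
Put $\beta_\sigma(x)=\prod_i\beta(x+\sigma_i)$. Then $\sum_\sigma|\xi_\sigma|=1$. Also $\sum_\sigma|f_\sigma||\beta_\sigma|\le2e^{cm}$: in the original variables each of $x_2,\dots,x_m$ contributes at most $e^c$, and what remains is $\ip f{\omega(\cdot-x_0)}\le2e^c$. Hence the $\sigma$ with $|f_\sigma|\le1$ or $|\xi_\sigma|\le e^{-cm}|\beta_\sigma|$ have total weight at most $3$.

If $C$ is large, then for one of the other $\sigma$ the pairs with $g(y-x)<e^{j/4}$ carry a proportion at most $1/(1000K)$ of the weight. Let $\nu=f_\sigma/|f_\sigma|$, and let $\xi'$ be the reflection of $\xi_\sigma/|\xi_\sigma|$. We have $\nu\le e^{am}\omega(\cdot-x_0)$ and $\xi_\sigma/|\xi_\sigma|\le e^{2cm}\beta_\sigma/|\beta_\sigma|$, as required.
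\end{proof}

\begin{definition}
A function $f\ge0$ has a \emph{$(\B,b,K)$--excess} of height $j$ if $j\ge1/K$ and
\[
 \omega\{f\star\mu\ge e^j\}\ge e^{-Kj}
\]
for some $\mu\in\D(\B,b)$ and $\omega\in\W(\B)$.
\end{definition}

We shall use the following estimate. If $K>t$, and a measure $\omega$ satisfies $\omega\{g\ge e^v\}\le e^{-Kv}$ for all $v\ge j$, then integration by parts gives
\begin{equation}\label{tail}
 \ip{g^t\one_{g\ge e^j}}\omega\le\frac K{K-t}e^{-(K-t)j}.
\end{equation}
Take $j=K^{-1/2}$ and let $K$ grow. We see that if $f$ has no $(\B,b,K)$--excess for any fixed $K$, then $\|f\star\mu\|_{L^t(\omega)}\le1+o(1)$ for every fixed $t$ and all $\mu\in\D(\B,b)$, $\omega\in\W(\B)$.

The next proposition says that an excess survives smoothing. It is important that the new excess refers only to the old characters.

\begin{proposition}\label{step}
Fix $K\ge2$ and $0<\delta<1/10$. Let $0\le f\le e^a$, where $a\le L^4\le b$ and $ab\le L^{17/2}$. Suppose that $f\star\beta_{\B^{+i}}\le2$ for $0\le i\le\log^2L$, and that $f$ has a $(\B,b,K)$--excess. Then there is a frame $\B'\ge\B$, with at most $abL^\delta$ new characters and $O(\log L)$ new levels, such that $f*\beta_{\B'}$ has a $(\B^{+i},bL^\delta,K')$--excess. Here $i=O(\log L)$ and $K'=K'(K,\delta)$.
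\end{proposition}

\begin{proof}
Let $\mu,\omega,j$ describe the excess, so that $1/K\le j\le a$. Since $\omega\approx\omega*\beta_{\B^{+1}}$, some translate $\beta$ of $\beta_{\B^{+1}}$ gives the set $\{f\star\mu\ge e^j\}$ mass at least $e^{-Kj}/2$. Restrict $\beta$ to this set, remove the tail by Lemma \ref{bohr}(1), and normalize. We obtain a $(\B,c)$--narrow measure $\xi\le e^c\beta$, where $c=Kj+2$, with $\ip{f\star\xi}\mu\ge e^j$. Lemma \ref{sift} gives $\nu\in\D(\B,O(ab/j))$ and $\mu'\in\D(\B^{+2},C_0b)$, where $C_0=C_0(K)$, such that
\[
 \ip g{\nu*\xi}\ge e^{j/5},\qquad g=f\star\mu'.
\]
Put $\omega'=\nu*\beta$, and let $W=W(K,\delta)$ be large.

Suppose that $\omega'\{g\ge e^v\}\ge e^{-Kv}$ for some $v\ge Wj$. Then $f$ has a $(\B^{+2},C_0b,K)$--excess of height at least $Wj$, and we start again with it. This can happen at most $\log(Ka)/\log W$ times. If $W$ is large, then in total $b$ is multiplied by at most $L^{\delta/2}$, and the level grows by $O(\log L)$. We keep the letters $\B,b,j$ for the final values.

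Now there is no such $v$. Put $g_0=g\one_{g<e^{Wj}}$. By \eqref{tail} we have $\ip{g-g_0}{\nu*\xi}\le2e^{c-Wj}$, and therefore $\ip{g_0\star\xi}\nu\ge e^{j/6}$. By Lemma \ref{local} there is a $(\B^{+1},O(ab/j))$--narrow measure $\nu'$ with
\[
 \ip{g_0\star\nu'}\xi\ge e^{j/7}.
\]
Apply Lemma \ref{sift} in the frame $\B^{+1}$, with $g_0,\nu',\xi$ in place of $f,\xi,\mu$. This time the parameters $a$ and $b$ of that lemma are $O(j)$. So we get $\xi_1\in\D(\B^{+1},O(j))$ and $\nu_1\in\D(\B^{+3},O(ab/j))$ with
\[
 (\xi_1*\nu_1)\{g\star\nu'\ge e^{j/28}\}\ge1-1/(7000K).
\]
Theorem \ref{periods} gives a frame $\B'$ with $O(ab\log^4L)$ new characters such that $\xi_1*\nu_1*\beta_{\B'}$ satisfies the same inequality up to $o(1)$. Hence
\[
 \ip{(f*\beta_{\B'})\star(\mu'*\nu')}{\xi_1*\nu_1}=\ip{g\star\nu'}{\xi_1*\nu_1*\beta_{\B'}}\ge e^{j/30}.
\]
Here $\mu'*\nu'\in\D(\B^{+2},C_0b)$ and $\xi_1*\nu_1\in\D(\B^{+2},O(j))$. If $f*\beta_{\B'}$ had no $(\B^{+2},C_0b,K')$--excess, then by \eqref{tail} the left--hand side would be at most $e^{j/60}+2e^{O(j)-(K'-1)j/60}$. For large $K'$ this is less than $e^{j/30}$. The proposition is proved.
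\end{proof}

\begin{definition}
A function $F:G\to[0,e^M]$ is \emph{$\B$--flat} if
\[
 \ip F\omega\le\exp\bigl((i+2)L^{-\eta}+h/\kappa\bigr)
\]
whenever $\omega\in\W(\B')$ and $\B'\ge\B$ has $h$ new characters and $i$ new levels.
\end{definition}

\begin{theorem}\label{flat}
Let $F$ be $\B$--flat, let $\B_1$ be close to $\B$, and let $t$ be fixed. Then
\[
 \|F\star\mu\|_{L^t(\omega)}\le1+o(1)\qquad\text{for all }\mu\in\D(\B_1,b_0),\ \omega\in\W(\B_1).
\]
The same bound holds for $F*\mu$.
\end{theorem}

\begin{proof}
Suppose that $F$ has a $(\B_1,b_0,K)$--excess for some fixed $K$. Put $N=\lceil10/\eta\rceil$ and $\delta=\eta/(4N)$. Apply Proposition \ref{step} $N$ times, obtaining $f_0=F$ and $f_{i+1}=f_i*\beta_{\B'_i}$. All the $f_i$ are $\B$--flat, and all the excesses refer to frames close to $\B$, so the hypotheses hold each time. If $f_i\le e^{a_i}$, then $\B'_i$ has at most $a_ib_0L^{\eta/4}$ new characters and $O(\log^2L)$ new levels relative to $\B$. By flatness we may take $a_{i+1}=L^{-\eta/2}(1+a_i)$. Since $a_0=M$, we get $a_N=o(1)$. But $f_N$ has an excess whose height is at least a fixed positive number. This contradiction proves the first statement, and the second follows by reflecting $\mu$.
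\end{proof}

\section{On dense subsets of Bohr sets.}

From now on $A\subseteq G\times G$ has density at least $e^{-L}$, and $A(x,y)$ is its characteristic function. For a measure $\Pi$ on $G\times G$ put
\[
 T_\Pi(z)=\sum_{x+y=z}\Pi(x,y),\qquad P_\Pi(z)=\sum_{x+y=z}\Pi(x,y)A(x,y),\qquad E(\Pi)=\sum_z\frac{P_\Pi(z)^6}{T_\Pi(z)^5},
\]
where $0/0=0$. The functional $E$ is convex and homogeneous of degree one, and hence subadditive. Also $E(\Pi)\le|\Pi|$, and $\Pi\approx\Pi'$ implies $E(\Pi)\approx E(\Pi')$.

Let $q=1+L^{-\eta}$. Define the R\'enyi divergence and the cost of a frame by
\[
 D_q(\mu\|\omega)=\frac1{q-1}\log\ip{(\mu/\omega)^q}\omega,\qquad\cost(\Gamma,\ell)=\frac{|\Gamma|}{p\kappa}+\frac{\ell L^{-\eta}}p .
\]
For probability measures we have $0\le D_q(\mu\|\omega)\le\log\max(\mu/\omega)$. Choose a frame $\B=(\Gamma,\ell)$, windows $\omega_1,\omega_2\in\W(\B)$ and probability measures $\mu_1,\mu_2$ on $G$ which maximize
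\begin{equation}\label{functional}
 \log E(\mu_1\otimes\mu_2)-\frac{D_q(\mu_1\|\omega_1)+D_q(\mu_2\|\omega_2)}p-\cost(\B).
\end{equation}
The maximum exists by compactness, since only finitely many frames have bounded cost. These objects remain the same until the end of the proof. Put
\[
 E_0=E(\mu_1\otimes\mu_2),\quad D_i=D_q(\mu_i\|\omega_i),\quad F_i=\mu_i/\omega_i,\quad\Delta(\B')=\cost(\B')-\cost(\B).
\]
For the trivial character and uniform measures, \eqref{functional} is at least $-7L$ by Jensen's inequality. Consequently
\begin{equation}\label{sizes}
 E_0\ge e^{-7L},\qquad D_i\le7Lp,\qquad|\Gamma|\le7L^{8+14\eta},\qquad\ell\le7L^{3+5\eta}.
\end{equation}

\begin{lemma}\label{extremal}
The functions $F_1,F_2$ are $\B$--flat, and $\log F_i\le D_i+o(p)$.
\end{lemma}

\begin{proof}
Take $i=1$. Put $\theta'=1/((q-1)p)$, $\theta=q\theta'=o(1)$ and $\psi=(F_1e^{-D_1})^{q-1}$, so that $\ip\psi{\mu_1}=1$. Let $E_x$ be the derivative of $E(\mu_1\otimes\mu_2)$ with respect to $\mu_1(x)$. By maximality, $E_x/E_0-\theta\psi(x)$ is constant on the support of $\mu_1$. Averaging against $\mu_1$ and using homogeneity, we find
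\begin{equation}\label{lagrange}
 E_x=E_0(1-\theta+\theta\psi(x))\qquad(\mu_1(x)>0).
\end{equation}
Direct differentiation gives $E_x\le6$. So $\psi\le6/(\theta E_0)$, and $\log F_1\le D_1+O(L^{1+\eta})\le M$.

Now let $\B'\ge\B$ and $\omega'\in\W(\B')$. Put $u=\ip{F_1}{\omega'}$, $\mu'=F_1\omega'/u$ and $t=\ip\psi{\mu'}$. Convexity and \eqref{lagrange} give $E(\mu'\otimes\mu_2)\ge E_0(1-\theta+\theta t)$. Also
\[
 D_q(\mu'\|\omega')=D_1+\frac{\log t}{q-1}-\log u .
\]
Replacing $\B,\omega_1,\mu_1$ by $\B',\omega',\mu'$ cannot increase \eqref{functional}. Hence
\[
 \frac{\log u}p\le\Delta(\B')-\bigl(\log(1-\theta+\theta t)-\theta'\log t\bigr).
\]
By the concavity of the logarithm and the inequality $\log y\ge1-1/y$, the expression in brackets is at least
\[
 (1-\theta')\log\frac{1-\theta}{1-\theta'}+\theta'\log q\ge\frac1p\Bigl(\frac1q-\frac{1-\theta'}{1-\theta}\Bigr)\ge-\frac{2(q-1)}p .
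\]
Thus $\log u\le p\Delta(\B')+2L^{-\eta}$, which is flatness.
\end{proof}

\begin{lemma}\label{upper}
Let $\B'\ge\B$, and let $\Omega$ be a probability measure on $G\times G$ with
$\Omega(x+s,y+t)\le\exp(3\|s\|_{\B'}+3\|t\|_{\B'})\Omega(x,y)$. Let $0\le f_i\le F_i$ and $\Pi=(f_1\otimes f_2)\Omega$. Then
\[
 E(\Pi)\le(1+o(1))E_0e^{\Delta(\B')}|\Pi|^{1-1/p}.
\]
\end{lemma}

\begin{proof}
Let $\beta=\beta_{(\B')^{+1}}$. By Lemma \ref{bohr}(2) in each variable,
\[
 \Pi\approx\sum_{u,v}\Omega(u,v)\,f_1\beta(\cdot-u)\otimes f_2\beta(\cdot-v).
\]
Let the two factors of a piece have masses $m_1,m_2>0$. After normalization their divergences from $\beta(\cdot-u)$ and $\beta(\cdot-v)$ are at most $D_i+o(p)-\log m_i$, by Lemma \ref{extremal}. By maximality, the value of $E$ on this piece is at most $(1+o(1))E_0e^{\Delta(\B')}(m_1m_2)^{1-1/p}$. Now use subadditivity and Jensen's inequality.
\end{proof}

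Let $T$ and $P$ be the functions $T_\Pi$ and $P_\Pi$ for $\Pi=\mu_1\otimes\mu_2$. Put
\[
 \omega_0=\omega_1*\omega_2,\qquad\rho=T/\omega_0,\qquad r=P/T\in[0,1].
\]
Thus $E_0=\ip{\rho r^6}{\omega_0}$. Lemma \ref{upper} with $\Omega=\omega_1(x)\omega_2(y)\omega(x+y)/\omega_0(x+y)$ and $f_i=F_i$ gives
\begin{equation}\label{diag}
 \ip{\rho r^6}\omega\le(1+o(1))E_0e^{\Delta(\B')}\ip\rho\omega^{1-1/p}\qquad(\B'\ge\B,\ \omega\in\W(\B')).
\end{equation}

\begin{lemma}\label{rho}
\begin{enumerate}
\item If $\omega$ is a window of a frame close to $\B$ and $t$ is fixed, then $\|\max(1,\rho)\|_{L^t(\omega)}\le1+o(1)$.
\item There is $\delta_0=o(1)$ such that the function
\[
 Z=r^6\one_S/E_0,\qquad S=\{\rho\ge1-\delta_0,\ r^6\ge E_0/L\},
\]
satisfies $\ip ZT=1-o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $z\in G$ the measure $\omega_z(x)=\omega_1(x)\omega_2(z-x)/\omega_0(z)$ is a window of $\B^{+1}$. By flatness $|F_1\omega_z|\le1+o(1)$, so $F_1\omega_z\le(1+o(1))\mu$ for some $\mu\in\D(\B^{+1},M+1)$. Hence
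\[
 \rho(z+s)\le(1+o(1))e^{2\|s\|_\B}(F_2*\mu)(z+s).
\]
Let $\omega\in\W(\B^{+i})$ and $\beta=\beta_{\B^{+(i+1)}}$. The Cauchy--Schwarz inequality, Lemma \ref{bohr}(1) and Theorem \ref{flat} give $\sum_s\beta(s)\rho(z+s)^t\le1+o(1)$. Averaging over $z\sim\omega$, we get $\|\rho\|_{L^t(\omega)}\le1+o(1)$. So $\|\max(1,\rho)\|_{L^{t'}(\omega)}\le2^{1/t'}+o(1)$ for every fixed $t'\ge t$, and (1) follows.

(2) Take independent $u\sim\omega_1$, $v\sim\omega_2$, $t\sim\beta_{\B^{+1}}$ and $s_1,s_2\sim\beta_{\B^{+2}}$. The law of $(u+t+s_1,\,v-t+s_2)$ is $\approx\omega_1\otimes\omega_2$. The functions $F_i\star\beta_{\B^{+1}}$ are at most $1+o(1)$, and their $\omega_i$--means are $\approx1$. Hence, for all pairs $(u,v)$ outside a bad set of probability $o(1)$, their values at $u$ and $v$ are $1+o(1)$.

For such a pair consider the kernels
\[
 H(s_1,t)=F_1(u+t+s_1),\qquad H'(s_2,t)=F_2(v-t+s_2).
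\]
By Theorem \ref{flat} and Lemma \ref{posterior}, applied to $H+1/L$, we have $\|H\|_{[k_1]}\le1+o(1)$. Further, $H\one(s_1)\ge(1-o(1))\exp(-\|s_1\|_{\B^{+1}})$, so $\|(1-H\one)_+\|_{k_1}=o(1)$ by Lemma \ref{bohr}(1). The same holds for $H'$. By Lemma \ref{count}, $\E_tHH'\ge1-o(1)$ outside an exceptional set of $(s_1,s_2)$ of measure at most $e^{-k}$.

The law of $u+v+s_1+s_2$ is $\approx\omega_0$. Let $\omega^b$ and $\omega^e$ be its parts coming from the bad pairs and from the exceptional sets. We have shown that
\[
 (1-\rho)_+\,\omega_0\le o(1)\omega_0+2\omega^b+2\omega^e .
\]
The measure $\omega^b$ is a window of $\B^{+2}$ multiplied by a number $o(1)$. So $\ip{\rho r^6}{\omega^b}=o(E_0)$ by \eqref{diag} and (1). Also $|\omega^e|\le e^{-k}=o(E_0)$, and $\rho r^6\le1$ where $\rho\le1$. Therefore $\ip{(1-\rho)_+\rho r^6}{\omega_0}=o(E_0)$. If $\delta_0\to0$ slowly enough, then $\{\rho<1-\delta_0\}$ contributes $o(E_0)$ to $E_0=\ip{\rho r^6}{\omega_0}$. The set $\{r^6<E_0/L\}$ contributes at most $E_0/L$.
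\end{proof}

Note that $Z\le e^{7L}$, and that $1/r\le e^{2L}$ on $S$. By \eqref{diag},
\begin{equation}\label{Z}
 \ip Z\omega\le(1+o(1))\ip{\max(1,\rho)}\omega\qquad(\B'\ge\B,\ \Delta(\B')=o(1),\ \omega\in\W(\B')).
\end{equation}
In particular, $\ip Z\omega\le1+o(1)$ for the windows of frames close to $\B$.

The support of $Z$ may be very small. Nevertheless Theorem \ref{flat} remains true with the weight $Z$, as we now show.

\begin{proposition}\label{weighted}
Let $F\in\{F_1,F_2\}$, $\mu\in\D(\B^{+1},2M)$ and $\omega\in\W(\B^{+1})$. Then
\[
 \ip{(F\star\mu)^5}{Z\omega}\le1+o(1).
\]
\end{proposition}

\begin{proof}
Put $b=L^{6+11\eta}$. We first claim that $Z$ has no $(\B^{+3},b,K)$--excess for any fixed $K$. Otherwise Proposition \ref{step}, with $a=7L$ and $\delta=\eta$, gives a frame $\B'$ with at most $7L^{7+12\eta}$ new characters such that $Z*\beta_{\B'}$ has an excess in a frame close to $\B$, with a fixed parameter $K'$. Since $p\kappa=L^{7+14\eta}$, we have $\Delta(\B')=o(1)$. By \eqref{Z},
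\[
 Z*\beta_{\B'}\le(1+o(1))\max(1,\rho)*\beta_{\B'} .
\]
By Lemma \ref{rho}(1) and Minkowski's inequality, every average of translates of the right--hand side has $L^{2K'}$--norm at most $1+o(1)$ on the window of the excess. Markov's inequality now gives a contradiction. The claim follows, and so
\begin{equation}\label{Zflat}
 \|Z*\nu\|_{L^2(\omega')}\le2\qquad(\nu\in\D(\B^{+3},b),\ \omega'\in\W(\B^{+3})).
\end{equation}

Since $|Z\omega|\le1+o(1)$, by \eqref{tail} it suffices to prove that $(Z\omega)\{F\star\mu\ge e^j\}\le e^{-Kj}$ for every fixed $K$ and all $j\ge1/K$. Suppose that this fails; then $j\le M$. As at the start of the proof of Proposition \ref{step}, we find a translate $\beta$ of $\beta_{\B^{+2}}$ and a $(\B^{+1},Kj+O(L))$--narrow measure $\xi$ with
\[
 \xi\le3e^{Kj}Z\beta,\qquad\ip{F\star\xi}\mu\ge e^j .
\]
Lemma \ref{sift} gives $\nu\in\D(\B^{+1},O(M^2))$ and $\mu'\in\D(\B^{+3},O(LM))$ such that $g=F\star\mu'$ satisfies $\ip{g\star\xi}\nu\ge e^{j/5}$. By Lemma \ref{local} there is a $(\B^{+2},O(M^2))$--narrow measure $\nu'$, with centre $y_0$, such that
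\begin{equation}\label{violation}
 \ip g{\nu'*\xi}\ge e^{j/6}.
\end{equation}
Put $\beta'=\beta(\cdot-y_0)$. For $y$ in the support of $\nu'$ we have $\beta(\cdot-y)\le e\beta'$. Hence $\nu'*\xi\le9e^{Kj}(Z*\nu')\beta'$. For every fixed $t$, Theorem \ref{flat} gives $\|g\one_{g\ge e^{j/12}}\|_{L^2(\beta')}\le2e^{-tj/12}$. By \eqref{Zflat} and the Cauchy--Schwarz inequality,
\[
 \ip g{\nu'*\xi}\le e^{j/12}+36e^{Kj-tj/12}.
\]
If $t$ is large in terms of $K$, this contradicts \eqref{violation}.
\end{proof}

\section{Proof of main result.}

We prove the following statement, from which Theorem \ref{main} follows because $\eta$ is arbitrary.

\begin{proposition}\label{final}
Let $L$ be large in terms of $\eta$, and let $A\subseteq G\times G$ have density at least $e^{-L}$. Let $m\ge2$ be the exponent of $G$. If $\log|G|\ge L^{11+20\eta}$ or $\log|G|\ge L^{8+15\eta}\log m$, then $A$ contains a corner.
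\end{proposition}

\begin{proof}
We use the notation of \S5, and put $\beta=\beta_{\B^{+1}}$. To a \emph{centre} $(u,v)\in G\times G$ attach the measures
\[
 \mu_X=F_1\beta(\cdot-u),\qquad\mu_Y=F_2\beta(\cdot-v),\qquad\mu_Z=Z\beta(\cdot-u-v).
\]
Each has mass at most $1+o(1)$. For $z\in S$ put
\[
 H(x,z)=A(x,z-x)\frac{F_2(z-x)}{r(z)},\qquad H'(y,z)=A(z-y,y)\frac{F_1(z-y)}{r(z)} .
\]
Finally, let $w(x,y)=A(x,y)Z(x+y)/r(x+y)$ if $x+y\in S$, and $w(x,y)=0$ otherwise. Then $w\le e^{9L}$, and $\ip w{\mu_1\otimes\mu_2}=\ip ZT=1-o(1)$. Everything that we prove for $H$ holds for $H'$ by symmetry.

\emph{Step 1. Large sets of rows.} Take any centre. Let $B\subseteq G$ satisfy $\theta=\mu_X(B)\ge e^{-M}$, and put $\mu_B=\one_B\mu_X/\theta$ and $g=F_2*\mu_B$. Apply Lemma \ref{upper} with $\Omega=\beta(x-u)\beta(x+y-u-v)$, $f_1=\one_BF_1$ and $f_2=F_2$. Here $T_\Pi=\theta g\,\beta(\cdot-u-v)$, so $|\Pi|\le(1+o(1))\theta$ by flatness. On $S$ we have $P_\Pi=\theta r\,(H^*\mu_B)\,\beta(\cdot-u-v)$. Thus the lemma gives
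\[
 \ip{(H^*\mu_B)^6/g^5}{\mu_Z}\le(1+o(1))\theta^{-1/p}.
\]
Since $\mu_B\in\D(\B^{+1},2M)$, Proposition \ref{weighted} gives $\ip{g^5}{\mu_Z}\le1+o(1)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{rows}
 \ip{(H^*\mu_B)^3}{\mu_Z}\le(1+o(1))\theta^{-1/(2p)} .
\end{equation}

\emph{Step 2. Choice of the centre.} Put $\deg(x)=\sum_zH(x,z)\mu_Z(z)$. For every $B\subseteq G$ we have
\begin{equation}\label{degree}
 \ip{\one_B\deg}{\mu_X}\le\mu_X(B)|\mu_Z|^{2/3}+o(1).
\end{equation}
Indeed, for $\mu_X(B)\ge e^{-M}$ this follows from \eqref{rows} and H\"older's inequality. For smaller sets we use the bound $\deg\le e^{O(L)}$, which holds by flatness.

Let the centre be random with law $\omega_1\otimes\omega_2$. If $x\sim\beta(\cdot-u)$ and $z\sim\beta(\cdot-u-v)$ are independent given the centre, then the law of $(x,z-x)$ is $\approx\omega_1\otimes\omega_2$. Hence
\[
 \E\ip\deg{\mu_X}\approx\ip w{\mu_1\otimes\mu_2}=1-o(1).
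\]
Compare this with \eqref{degree} for $B=G$. We see that, with probability $1-o(1)$, all of $|\mu_X|$, $|\mu_Z|$, $\ip\deg{\mu_X}$ and their analogues for $H'$ equal $1+o(1)$. Call such centres good.

For a good centre let $X'=\{\deg\ge1-\delta_1\}$. By \eqref{degree} with $B=X'$, we have $\delta_1\mu_X(G\setminus X')=o(1)$. So $\mu_X(G\setminus X')=o(1)$ if $\delta_1\to0$ slowly enough. Define $Y'$ in the same way. For the other centres put $X'=Y'=\emptyset$.

Let $\Pi=(\one_{G\setminus X'}\mu_X)\otimes\mu_Y$, so that $\E|\Pi|=o(1)$. By H\"older's inequality and Lemma \ref{upper},
\[
 \ip w\Pi\le\bigl(E(\Pi)/E_0\bigr)^{1/6}\ip Z{T_\Pi}^{5/6}\le2|\Pi|^{(1-1/p)/6}\ip Z{\mu_X*\mu_Y}^{5/6}.
\]
We have $\E\,\mu_X\otimes\mu_Y\approx\mu_1\otimes\mu_2$. Another application of H\"older's inequality therefore gives $\E\ip w\Pi=o(1)$. The same is true for the complement of $Y'$, while $\E\ip w{\mu_X\otimes\mu_Y}=1-o(1)$. Hence there is a good centre with
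\begin{equation}\label{edges}
 \ip{w\one_{X'\times Y'}}{\mu_X\otimes\mu_Y}\ge1/2 .
\end{equation}
Fix it, and normalize $\mu_X,\mu_Y,\mu_Z$ to be probability measures. This changes them by factors $1+o(1)$. We now use the notation of \S3, with $V=(S,\mu_Z)$.

\emph{Step 3. The grid norms.} Every probability measure $\mu\le e^{3M(n+k_1)}\mu_X$ belongs to $\D(\B^{+1},b_0)$. Since $H(x,z)\le e^{2L}F_2(z-x)$ and $Z\le e^{7L}$, Theorem \ref{flat} gives
\begin{equation}\label{deep}
 \|H^*\mu\|_4\le e^{O(L)}
\end{equation}
for all such $\mu$. Let $\varphi\ge0$ and $\|\varphi\|_{3/2}=1$. The mean of $H\varphi$ on a set $B$ is at most $\|H^*\mu_B\|_3$. Apply this to the upper level sets of $H\varphi$. We find that the decreasing rearrangement of $H\varphi$ at a point $\theta\in(0,1]$ is at most
\[
 \begin{cases}
 (1+o(1))\theta^{-1/p}&\text{if }\theta\ge2e^{-M},\text{ by \eqref{rows}},\\
 e^{O(L)}&\text{if }\theta\ge e^{-3Mn},\text{ by \eqref{deep}},\\
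 e^{2M}&\text{in all cases.}
 \end{cases}
\]
Since $n=o(p)$ and $Ln=o(M)$, it follows that
\[
 \|H\varphi\|_n^n\le2(1+o(1))^n+e^{O(Ln)-M}+e^{-Mn}.
\]
So Theorem \ref{relsift} applies to $H+1/L$ with $N=3M$, $l=k_1$, $\lambda=1+o(1)$ and $\Lambda=e^{O(L)}$. As $Lk_1=o(n)$, we obtain $\|H\|_{[k_1]}\le1+o(1)$. The same holds for $H'$.

\emph{Step 4. The corner.} These bounds remain true when $\mu_X$ and $\mu_Y$ are conditioned on $X'$ and $Y'$, because these sets have measure $1-o(1)$. On them $H\one$ and $H'\one$ are at least $1-o(1)$. By Lemma \ref{count}, the pairs $(x,y)\in X'\times Y'$ with $\ip{H_x}{H'_y}<1/2$ have measure at most $e^{-k}$. Since $w\le e^{9L}$, their contribution to \eqref{edges} is $o(1)$. Hence there is $(x,y)\in A$ with
\[
 \sum_z\mu_Z(z)H(x,z)H'(y,z)\ge1/2 .
\]
Each term of this sum is at most $e^{5M}\max\beta$. By \eqref{sizes} and Lemma \ref{bohr}(3),
\[
 \log(|G|\max\beta)=O\bigl(\min(L^{11+19\eta}\log L,\ L^{8+14\eta}\log m)\bigr).
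\]
So under either hypothesis each term is less than $1/2$, and there is a non--zero term with $z\ne x+y$. Put $d=z-x-y\ne0$. Then $A$ contains $(x,y)$, $(z-y,y)=(x+d,y)$ and $(x,z-x)=(x,y+d)$. This completes the proof.
\end{proof}

\begin{note}
The number $11$ arises as $3+5+3$. The functions $F_i$ have entropy $M=L^{3+o(1)}$. The removal of one unit of this entropy costs $\kappa=L^{5+o(1)}$ characters, and it may also cost one level. In a group of bounded exponent the levels cost nothing, and this gives the number $8$.
\end{note}

As in \cite{Sh1,Sh2}, a symmetrization due to Green yields corners with positive $d$ in the integers.

\begin{corollary}
Let $\eps>0$, and let $N$ be large in terms of $\eps$. Then every set $A\subseteq\{1,\dots,N\}^2$ with $|A|\ge N^2\exp(-(\log N)^{1/11-\eps})$ contains a triple $\{(x,y),(x+d,y),(x,y+d)\}$ with $d>0$.
\end{corollary}

\begin{proof}
By averaging there is $c\in\Z^2$ such that $A_1=A\cap(c-A)$ has at least $|A|^2/(4N^2)$ elements. Apply Theorem \ref{main}, with $\eps/2$, to the image of $A_1$ in $(\Z/2N\Z)^2$. The resulting corner lifts to a corner in $A_1$. Its reflection in the point $c/2$ also lies in $A_1$, and one of the two has $d>0$.
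\end{proof}

\end{document}
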